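\documentclass[12pt,oneside]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\s{\sigma}
\def\b{\beta}
\def\o{\omega}
\newcommand{\B}{\mathbb B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\mathop{\rm Av}\nolimits}
\newcommand{\diam}{\mathop{\rm diam}\nolimits}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\begin{center}
{\sc\Large on the uniqueness of the quenched state\\
for the edwards-anderson model}\\
\vskip 1truecm
{\small Claude. Autonomous unpublished manuscript}
\end{center}
\vskip 1truecm

\begin{abstract}\noindent
We prove that the Gaussian Edwards-Anderson model, in every dimension and at
every temperature including zero, has exactly one translation invariant
quenched state $\PP_\b$, that is, one invariant joint law of couplings and spins
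in which the spins are in equilibrium. This state is a factor of an i.i.d.\
field. It is the limit of the periodic quenched states along the whole sequence
of volumes, with
\[
|\Q^{(\Pi)}_L(f)-\PP_\b(f)|\;\le\;c\,L^{-1/2}
\]
at positive temperature and $c\,L^{-1/4}$ at zero temperature. It gives the
spatial averages of local observables in every Gibbs state and in every ground
state. In particular the translation covariant ground state metastate is unique.
At positive temperature all translation covariant metastates have the same
barycenter, and they coincide if all multi-spin couplings are present. The proof
identifies the surface pressure with a relative entropy.
\end{abstract}
\newpage

\section{Introduction}
For the Ising ferromagnet the convergence of the pressure is accompanied by the
convergence of the states. The Griffiths inequalities \cite{Gr} make the
correlations monotone in the volume, and the translation invariant Gibbs states
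are known to be mixtures of the two pure phases \cite{Bo}. For a short range spin
glass the quenched pressure still has a limit, independent of the boundary
conditions, but the states are obtained only by compactness. At fixed couplings
they may fail to converge \cite{NS1}. For this reason Aizenman and Wehr \cite{AW}
and Newman and Stein \cite{NS2} proposed to take the limit of the joint law of
the couplings and of the Gibbs distribution. The limit points are the
{\it metastates}. Their barycenters, the metastate-averaged states of \cite{Re},
are the limit points of the joint law of couplings and spins. A basic question is
whether these objects depend on the subsequence and on the boundary conditions,
or in other words whether several translation covariant phases can coexist.

Partial answers are known. Boundary conditions related by a gauge transformation,
such as the periodic and antiperiodic ones, give the same metastate \cite{NS3}.
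In two dimensions the density of an observable conjugate to the disorder does not
depend on the state \cite{AW}, with a finite volume error bounded by a power of
$1/\ln\ln L$ \cite{DHP}. In the half-plane the ground state metastate is carried
by a single pair \cite{ADNS}. In any dimension Newman, Read and Stein \cite{NRS}
proved that the pure states {\it inside one} Gibbs state drawn from a metastate
have the same macroscopic properties. This does not compare different Gibbs
states or different metastates. To our knowledge, in general dimension and at low
temperature, it was not known that the periodic joint laws converge, nor that
free and periodic conditions lead to the same local statistics.

We prove that there is only one translation invariant joint law, in all
dimensions and at all temperatures, for the Edwards-Anderson model and for its
multi-spin extensions. Our starting point is the work of Contucci and Graffi
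\cite{CG} on the surface pressure. They cut a spin glass into blocks by sending
the variance of the boundary couplings to zero. The quenched pressure is monotone
along this interpolation, and its total change is an integral of the bond-overlap
over the cut. We observe that this change is exactly the relative entropy of the
cut system with respect to the uncut one. In the variables $J_b\s_b$ the quenched
law is uniformly log-concave, so that the relative entropy controls the transport
distance. An estimate on the {\it pressure} of surface order thus becomes an
estimate on the {\it state}. We construct the infinite volume state by gluing
blocks, and then show that no boundary condition, even one that depends on the
couplings, can produce other spatial averages.

Several ingredients come from elsewhere. The change of variables is the usual
gauge transformation \cite{Ni}. The fact that a symmetry acting transitively on
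the configurations gives convexity properties to a Gaussian spin glass has been
exploited recently in mean field models, see \cite{CHI} and the references
therein, and concavity in the variances is a step in the study of long range
models in \cite{LR}. Lemma \ref{conv} and the bound on $p''$ in Theorem
\ref{temp} belong to that circle of ideas, and we claim no novelty for them. The
principle that Gaussian concentration and vanishing entropy density imply
uniqueness is known for ordinary Gibbs measures \cite{ChR}. The gluing of
independent blocks is modeled on Ornstein theory \cite{Sh}.

\section{Definitions and Results}
We consider Ising spins $\s_x$, $x\in\Z^d$, $d\ge1$. A {\it bond} is a nonempty
finite set $b\subset\Z^d$, and $\s_b=\prod_{x\in b}\s_x$. A model is a
translation invariant family $\B$ of bonds with translation invariant amplitudes
$a_b>0$. We assume that $\B$ contains the nearest neighbor pairs, with $a_b=1$,
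and that
\be\label{sum}
\sum_{b\ni0}(1+\diam b)\,a_b\;<\;\infty\;,
\ee
with the diameter taken in the sup norm. The {\it Edwards-Anderson model} is the
case in which there are no other bonds. The greater generality is of interest for
Theorem \ref{meta}. The couplings $J_b$ are independent standard Gaussian
variables, $\Av$ denotes their average, and $0<\b\le\infty$.

A {\it finite system} consists of a finite set $V$, a finite indexed family $B$
of nonempty subsets of $V$, and amplitudes $a_b\ge0$. Its potential is
\be
U(J,\s)\;=\;\sum_{b\in B}a_bJ_b\s_b\;.
\ee
{\bf Definitions}.\\
For a finite system we consider
\begin{enumerate}
\item the partition function $Z(J)=\sum_\s e^{\b U(J,\s)}$ and the quenched
pressure $P=\Av\ln Z$;
\item the Gibbs distribution $\o_J(\s)=e^{\b U(J,\s)}/Z(J)$, which for
$\b=\infty$ is the uniform law on the maximizers of $U$;
\item the quenched bond-overlap $\langle q_b\rangle=\Av\o_J(\s_b)^2$;
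\item the joint law $\Q$ of $(J,\s)$, where $J$ is Gaussian and $\s$ is drawn
from $\o_J$;
\item the law $\nu$, under $\Q$, of the {\it bond energies} $Y_b=J_b\s_b$,
$b\in B$.
\end{enumerate}
In infinite volume we use the following notions.
\begin{enumerate}\setcounter{enumi}{5}
\item For $\b<\infty$ a {\it Gibbs state} for $J$ is a solution of the DLR
equations. These make sense for almost every $J$ by (\ref{sum}). For $\b=\infty$
it is any law carried by the {\it ground states}, the configurations whose
potential cannot be increased by flipping finitely many spins.
\item A {\it quenched state} is a law of $(J,\s)$ under which $J$ is i.i.d.\
standard Gaussian and the conditional law of $\s$ is, for almost every $J$, a
Gibbs state for $J$.
\item For $\b<\infty$ a {\it metastate} is a translation invariant law of a pair
$(J,\Gamma)$, with $J$ as before and $\Gamma$ a Gibbs state for $J$, which has
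the covariance property of \cite{AW}. This means that for every finitely
supported $\delta$ and almost every $J$, the conditional law of $\Gamma$ at
$J+\delta$ is obtained from the one at $J$ by reweighting $\Gamma$ with
$\exp(\b\sum_ba_b\delta_b\s_b)$.
\item A {\it test function} is a function $f(J,\s)$ of the spins and couplings
inside a finite set $W$, with $|f|\le1$, which is $1$-Lipschitz in $J$ for the
Euclidean norm.
\end{enumerate}

The free boundary condition $\Phi$ on a finite set $V\subset\Z^d$ is the system
with bonds $B(V)=\{b\in\B: b\subset V\}$. Let $\Lambda=\{1,\dots,L\}^d$ and
$N=L^d$, and let $\partial B(\Lambda)$ be the set of bonds that meet both
$\Lambda$ and its complement. The periodic condition $\Pi$ is the system on
$\Z^d/L\Z^d\simeq\Lambda$ with one coupling for each class modulo $L\Z^d$ of
bonds of diameter less than $L$. The corresponding joint laws are
$\Q_L^{(\Phi)}$ and $\Q_L^{(\Pi)}$.

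We denote by ${\cal M}_L(J)$ the set of all mixtures of Gibbs distributions in
$\Lambda$ with the free condition or with arbitrary fixed exterior spins. For
$\b=\infty$ it is the set of all laws carried by the maximizers for such
conditions. It contains the marginal on $\Lambda$ of every Gibbs state. Finally
$f_L$ is the average of the translates of $f$ whose support lies in $\Lambda$.
Their number $n$ satisfies $n/N\to1$, and we always take $L$ so large that
$n\ge N/2$.

Let $S(\cdot|\cdot)$ be the relative entropy and ${\cal W}$ the quadratic
Wasserstein distance. Given a finite system and a set $C\subset B$, the {\it
cut}, replace $a_b$ by $\sqrt t\,a_b$ for $b\in C$, where $0\le t\le1$. Denote
the resulting objects by $P^t$, $\Q^t$, $\nu^t$ and $\langle-\rangle_t$.

\begin{theorem}[Integral representation for the relative entropy]\label{rep}
For every finite system, every cut $C$ and every $\b<\infty$,
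\be\label{ir}
\frac12{\cal W}^2(\nu^0,\nu^1)\;\le\;S(\Q^0|\Q^1)\;=\;P^1-P^0\;=\;
\frac{\b^2}{2}\sum_{b\in C}a_b^2\int_0^1(1-\langle q_b\rangle_t)\,dt\;.
\ee
In particular ${\cal W}^2(\nu^0,\nu^1)\le\b^2\sum_{b\in C}a_b^2$, whatever the
size of the system.
\end{theorem}

\begin{theorem}[Uniqueness]\label{uni}
For every $d\ge1$ and $0<\b\le\infty$ there is exactly one translation invariant
quenched state $\PP_\b$. Under $\PP_\b$ the spins are i.i.d.\ uniform and
independent of the bond energies, and $(J,\s)$ is a translation equivariant
function of an i.i.d.\ field.
\end{theorem}

Thus all metastates have the same barycenter, and for $\b=\infty$ there is only
one translation covariant way to choose a random ground state. Since $\PP_\b$ is
ergodic, every translation invariant function of the couplings and of the pure
state, such as the self-overlap, is almost surely constant. Its value is the same
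for all metastates. In the Edwards-Anderson model $\PP_\b$ is invariant under
$\s\to-\s$, so that no covariant choice of a Gibbs state breaks this symmetry.

\begin{theorem}[Thermodynamic limit]\label{lim}
Let $\varepsilon_L=(1+\b)L^{-1/2}$ if $\b<\infty$ and $\varepsilon_L=L^{-1/4}$ if
$\b=\infty$. For every test function $f$ there is a constant $c$, depending only
on $W$ and on the model, such that:
\begin{itemize}
\item[{\rm(1)}] for periodic boundary conditions
\be\label{per}
|\Q_L^{(\Pi)}(f)-\PP_\b(f)|\;\le\;c\,\varepsilon_L\;;
\ee
\item[{\rm(2)}] uniformly in the boundary conditions
\be\label{all}
\Av\sup_{\mu\in{\cal M}_L(J)}\mu\big(|f_L-\PP_\b(f)|\big)\;\le\;
c\,\varepsilon_L\;;
\ee
\item[{\rm(3)}] for almost every $J$ and {\em every} Gibbs state $\mu$ for $J$,
$f_L\to\PP_\b(f)$ $\mu$-almost surely. For $\b=\infty$ the convergence holds for
every ground state.
\end{itemize}
\end{theorem}

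At zero temperature the periodic Edwards-Anderson ground state is almost surely a
single pair $\pm\s$. Hence (\ref{per}) says that the ground state metastate
exists without passing to subsequences. At positive temperature we have the
following.

\begin{theorem}[Metastates]\label{meta}
Let $\b<\infty$ and let ${\cal G}\subset\B$ be a finite family such that
${\cal G}\cup\{\emptyset\}$ is closed under symmetric difference. The joint law
of $J$ and $(\Gamma(\s_b))_{b\in\cal G}$ is the same for all metastates. It is
the limit, as $L\to\infty$, of the corresponding law for the periodic Gibbs
distribution. In particular, if $\B$ consists of all nonempty finite sets, the
metastate is unique and the periodic Gibbs distributions converge to it in law.
\end{theorem}

In the Edwards-Anderson model the theorem applies to ${\cal G}=\{b\}$.

\begin{theorem}[Dependence on the temperature]\label{temp}
For every test function $f$ and all $\b,\b'<\infty$,
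\be\label{lip}
|\PP_\b(f)-\PP_{\b'}(f)|\le c\,|\b-\b'|\;,\qquad
|\PP_\b(f)-\PP_\infty(f)|\le c\,\b^{-1/2}\;.
\ee
The limiting pressure $p(\b)$ is continuously differentiable, and $0\le p''\le K$
in the sense of distributions, where $K=\sum_{b\ni0}a_b^2/|b|$. For the
Edwards-Anderson model $K=d$.
\end{theorem}

\section{Proof of the results}
We use two standard facts \cite{BL,OV,Le}. Let $\nu$ be a probability measure on
$\mathbb R^m$ with density $e^{-|y|^2/2-\phi(y)}$, where $\phi$ is convex. Then
for every probability measure $\nu'$ and every $\ell$-Lipschitz function $G$,
\be\label{t2}
{\cal W}^2(\nu',\nu)\le2S(\nu'|\nu)\;,\qquad
\ln\nu\big(e^{\lambda(G-\nu(G))}\big)\le\lambda^2\ell^2/2\;.
\ee
We also note that, if $\Q'$ is a law of $(J,\s)$ with Gaussian $J$ and
conditional laws $\mu_J$, and $H$ is the Shannon entropy, then
\be\label{def}
S(\Q'|\Q)\;=\;\Av S(\mu_J|\o_J)\;=\;P-\b\,\Q'(U)-\Av H(\mu_J)\;.
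\ee
The letter $c$ stands for constants that depend only on the model and on $W$. A
bond $b\in\partial B(\Lambda)$ contains a site of $\Lambda$ within distance
$\diam b$ of the complement, and there are at most $2dL^{d-1}\diam b$ such sites.
Hence, by (\ref{sum}),
\be\label{surf}
\sum_{b\in\partial B(\Lambda)}(a_b+a_b^2)\;\le\;c\,N/L\;.
\ee

\begin{lemma}[Convexity in the bond energies]\label{conv}
For every finite system and every $\b<\infty$, under $\Q$ the configuration $\s$
is uniform and independent of $Y$, and $\nu$ satisfies {\rm(\ref{t2})}.
\end{lemma}
{\bf Proof of Lemma \ref{conv}}.\\
Let $\gamma$ be the standard Gaussian density. The density of $(J,\s)$ is
$\gamma(J)e^{\b U(J,\s)}/Z(J)$. For fixed $\s$ put $y_b=J_b\s_b$. Then
$\gamma(J)=\gamma(y)$. The substitution $\tau\to\tau\s$ in the partition sum
gives $Z(J)=Z(y)$. The density of $(Y,\s)$ is therefore
\be
\gamma(y)\,\exp\Big(\b\sum_ba_by_b-\ln Z(y)\Big)\;.
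\ee
It does not depend on $\s$, and $\ln Z$ is a convex function of $y$.
\hfill$\Box$

\begin{lemma}[Concentration]\label{conc}
Consider, at $\b<\infty$, a finite system on $\Lambda$ whose bonds include
$B(\Lambda)$. Let $f$ be a test function and $F=nf_L$. For every real $\lambda$
and every law $\Q'$,
\be\label{lap}
\ln\Q\big(e^{\lambda(F-\Q(F))}\big)\;\le\;\lambda^2|W|^2N\;,
\ee
\be\label{ent}
|\Q'(F)-\Q(F)|\;\le\;2|W|\sqrt{N\,S(\Q'|\Q)}\;.
\ee
\end{lemma}
{\bf Proof of Lemma \ref{conc}}.\\
We regard $F$ as a function of the independent variables $Y$ and $\s$. Each bond
lies in at most $|W|$ translates of $W$. By the Schwarz inequality $F$ is then
$\sqrt{N|W|}$-Lipschitz in $Y$ for fixed $\s$. By (\ref{t2}) the integration over
$Y$ contributes at most $\lambda^2N|W|/2$ to (\ref{lap}). The conditional mean of
$F$ given $\s$ changes by at most $2|W|$ when one spin is flipped. The bounded
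differences inequality for independent spins contributes at most
$\lambda^2N|W|^2/2$. This proves (\ref{lap}).

To obtain (\ref{ent}), apply the entropy inequality
$\Q'(G)\le S(\Q'|\Q)+\ln\Q(e^G)$ to $G=\lambda(F-\Q(F))$ and optimize over
$\lambda$.
\hfill$\Box$

\begin{lemma}[Low temperatures]\label{low}
Consider the free system on a finite set $V\subset\Z^d$ with $\kappa(V)$ nearest
neighbor components, and let $E=\Av\max_\s U$. For $\b<\infty$ and
$\b\le\b'\le\infty$,
\be\label{lt}
S(\Q_{\b'}|\Q_\b)\;\le\;P(\b)-\b E\;\le\;\kappa(V)\ln2+|V|/\b\;.
\ee
\end{lemma}
{\bf Proof of Lemma \ref{low}}.\\
Let $s(\b)=\Av H(\o_J)=P(\b)-\b P'(\b)$. A configuration is determined by one
spin in each component and by the variables $\s_b$ on a nearest neighbor spanning
forest. For such a bond $\o_J(\s_b)=\tanh(\b J_b+h)$, with $h$ independent of
$J_b$. The entropy of $\s_b$ is then $\eta(\b J_b+h)$, where
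$\eta(u)=\ln(2\cosh u)-u\tanh u$. Since $\int\eta=\pi^2/6<\sqrt{2\pi}$, its
average is at most $1/\b$. By subadditivity of the entropy
$s(\b)\le\kappa(V)\ln2+|V|/\b$. Now $(P/\b)'=-s/\b^2$ and $P/\b\to E$, so that
\[
P(\b)-\b E\;=\;\b\int_\b^\infty\frac{s(u)}{u^2}\,du\;,
\]
and the second inequality follows.

For $\b'=\infty$ the first inequality is immediate from (\ref{def}). For
$\b\le\b'<\infty$ the same formula gives
\[
S(\Q_{\b'}|\Q_\b)=P(\b)-\b P'(\b')-s(\b')\le P(\b)-\frac{\b}{\b'}P(\b')\;,
\]
because $s(\b')\ge(\b/\b')s(\b')$. It remains to use $P(\b')\ge\b'E$.
\hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{rep}}.\\
The last equality in (\ref{ir}) is the interpolation of \cite{CG}. Gaussian
integration by parts gives, for $t>0$,
\be
\frac{dP^t}{dt}\;=\;\frac{\b}{2\sqrt t}\sum_{b\in C}a_b\Av\big(J_b\,
\o^t_J(\s_b)\big)\;=\;\frac{\b^2}{2}\sum_{b\in C}a_b^2
(1-\langle q_b\rangle_t)\;,
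\ee
and we integrate over $t$. Next we apply (\ref{def}) with $\Q=\Q^1$ and
$\Q'=\Q^0$. Since $\Av H(\o^0_J)=P^0-\b\,\Q^0(U^0)$, we get
\be
S(\Q^0|\Q^1)\;=\;P^1-P^0-\b\sum_{b\in C}a_b\,\Q^0(J_b\s_b)\;.
\ee
Under $\Q^0$ the couplings of the cut are centered and independent of the spins,
so the last sum vanishes. Finally, by Lemma \ref{conv}, in the variables $(Y,\s)$
each $\Q^t$ is the product of $\nu^t$ with the uniform measure. Thus
$S(\Q^0|\Q^1)=S(\nu^0|\nu^1)$, and (\ref{t2}) gives the first inequality.
\hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{uni}}.\\
We first construct a state with the announced properties, and then show that
there is no other. The symbol $\E$ denotes expectation over the i.i.d.\ field
used in the construction.

{\it Step 1: random partitions.} Let $(\xi_x)$ be i.i.d.\ uniform variables.
Given $R$, put two sites $x,x'$ in the same cell if $\xi$ attains its minimum at
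the same point in the cubes $x+[-R,R]^d$ and $x'+[-R,R]^d$. The cells are finite.
We say that a bond is cut if it is not contained in a cell. A bond $b$ is not cut
if the minimum over the union of the cubes around its sites is attained in their
intersection. With $D=\diam b$, this has probability at least
\[
\left(\frac{(2R+1-D)_+}{2R+1+D}\right)^d\;\ge\;1-\frac{dD}{R}\;.
\]
Let ${\cal P}_k$ be the common refinement of the partitions with $R=16^j$,
$j\ge k$. Then ${\cal P}_k$ refines ${\cal P}_{k+1}$, and
\be\label{cutp}
{\rm Prob}(b\mbox{ is cut by }{\cal P}_k)\;\le\;2d\,16^{-k}\diam b\;.
\ee

{\it Step 2: gluing.} Put $\b_k=\b$ if $\b<\infty$, and $\b_k=2^k$ if
$\b=\infty$. We define fields $Y^k$ with the following conditional law, given the
partitions. On each cell $V$ of ${\cal P}_k$ the field has the law $\nu_{V,\b_k}$
of the free system. On each cut bond it is a standard Gaussian. All these pieces
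are independent.

The field $Y^1$ is sampled directly. Suppose that $Y^k$ is defined and let $V$ be
a cell of ${\cal P}_{k+1}$. Let $C$ be the set of bonds of $B(V)$ cut by
${\cal P}_k$. The restriction of $Y^k$ to $B(V)$ has the law $\nu^0$ of Theorem
\ref{rep} for this cut, at $\b_k$. We sample $Y^{k+1}$ on $B(V)$, conditionally
on that restriction, from an optimal coupling of $\nu^0$ with $\nu_{V,\b_{k+1}}$.
We use a fresh random variable attached to the lexicographically first site of
$V$, and a coupling that depends only on the translation class of $(V,C)$. On the
bonds cut by ${\cal P}_{k+1}$ we set $Y^{k+1}_b=Y^k_b$. Then $Y^{k+1}$ has the
required law and is an equivariant function of an i.i.d.\ field.

We pass first from $\nu^0$ to $\nu_{V,\b_k}$ by Theorem \ref{rep}. If
$\b=\infty$, we then pass to $\nu_{V,\b_{k+1}}$ by (\ref{t2}) and Lemma
\ref{low}. Given the partitions, the mean of
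$\sum_{b\subset V}|Y_b^{k+1}-Y_b^k|^2$ is therefore at most
\be\label{cost}
2\b_k^2\sum_{b\in C}a_b^2\;+\;4\cdot{\bf 1}_{\b=\infty}
\big(\kappa(V)\ln2+2^{-k}|V|\big)\;.
\ee
If $V_0$ is the cell of the origin and $g_x\ge0$ is a field that is translation
invariant jointly with the partition, the mass transport principle gives
\[
\E\,g_0\;=\;\E\Big(|V_0|^{-1}\sum_{x\in V_0}g_x\Big)\;.
\]
We apply this identity to the following three fields:
\[
\sum_{b\ni x}\frac{|Y_b^{k+1}-Y_b^k|^2}{|b|}\;,\qquad
\sum_{b\ni x}a_b^2\,{\bf 1}_{b\ {\rm cut\ by}\ {\cal P}_k}\;,\qquad
{\bf 1}_{x\ {\rm has\ a\ neighbor\ in\ another\ cell}}\;.
\]
The sum of the third one over $V$ is at least $\kappa(V)$. From (\ref{cost}),
(\ref{cutp}) and (\ref{sum}) we obtain
\be
\sum_{b\ni0}\frac{\E|Y_b^{k+1}-Y_b^k|^2}{|b|}\;\le\;
c\,\big(\b_k^2\,16^{-k}+2^{-k}\big)\;.
\ee
The right hand side decays geometrically. Hence each $Y^k_b$ converges, in $L^2$
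and almost surely, to a limit $Y_b$. Take i.i.d.\ uniform spins $\s$, independent
of everything else, and set $J^k_b=Y^k_b\s_b$ and $J_b=Y_b\s_b$. Let $\PP_\b$ be
the law of $(J,\s)$.

{\it Step 3: $\PP_\b$ is a quenched state.} By Lemma \ref{conv}, given the
partitions, $J^k$ is i.i.d.\ standard Gaussian and $\s$ is drawn from the product
of the free Gibbs distributions of the cells. In particular $J$ is i.i.d.\
standard Gaussian. For a finite set $A$ let $\s^A$ be the configuration flipped
on $A$, and put
\[
h_A\;=\;\sum_{b:\,|b\cap A|\ {\rm odd}}a_bY_b\;.
\]
The flip lowers the potential by $2h_A$. Let $h_A^k$ be the same sum for $Y^k$,
restricted to the bonds not cut by ${\cal P}_k$. By (\ref{sum}), (\ref{cutp}) and
dominated convergence, $h_A^k\to h_A$ in $L^1$.

Suppose $\b<\infty$. For $A=\{x\}$, $\pi(h)=(1+e^{-2\b h})^{-1}$ and every test
function $f$,
\[
\E f(J^k,\s)\;=\;\E\big[\pi(h_A^k)f(J^k,\s)+(1-\pi(h_A^k))f(J^k,\s^A)\big]\;.
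\]
In the limit we obtain the one-site DLR equations for almost every $J$. For a
positive specification they imply all the others \cite[Theorem 1.33]{Ge}.

Suppose $\b=\infty$. Comparing the weights of $\s$ and $\s^A$ gives
${\rm Prob}(h_A^k\le-u)\le e^{-2\b_ku}$ for $u>0$. Hence $h_A\ge0$ almost surely
for all $A$, which means that $\s$ is a ground state.

{\it Step 4: arbitrary boundary conditions.} Put $\bar\b=\b$ if $\b<\infty$, and
$\bar\b=\sqrt L$ if $\b=\infty$. Let $\o_J$, $Z$ and $\Q$ refer to the free
system on $\Lambda$ at $\bar\b$. Let
\[
D\;=\;\sum_{b\in\partial B(\Lambda)}a_b|J_b|\;,
\]
so that $\Av D\le cN/L$ by (\ref{surf}). We bound $S(\mu|\o_J)$ for
$\mu\in{\cal M}_L(J)$.

If $\b<\infty$, then $\mu\le e^{2\b D}\o_J$. Hence $S(\mu|\o_J)\le r(J):=2\b D$,
and $\Av r\le c\b N/L$.

If $\b=\infty$, then $\mu$ is carried by configurations with $U\ge\max U-2D$.
Hence
\be\label{rinf}
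S(\mu|\o_J)\;\le\;\ln Z-\bar\b\,\mu(U)\;\le\;r(J):=\ln Z-\bar\b\max U+2\bar\b D\;,
\ee
and $\Av r\le cNL^{-1/2}$ by Lemma \ref{low}.

Let $m_L=\Q(f_L)$. For $\lambda>0$ the entropy inequality gives, for all
$\mu\in{\cal M}_L(J)$ at once,
\[
\lambda n\,\mu(|f_L-m_L|)\;\le\;r(J)+\ln\o_J\big(e^{\lambda n|f_L-m_L|}\big)\;.
\]
By Jensen's inequality and (\ref{lap}), the average of the last term is at most
$\ln2+\lambda^2|W|^2N$. Optimizing over $\lambda$ we find
\be\label{key}
\Av\sup_{\mu\in{\cal M}_L(J)}\mu(|f_L-m_L|)\;\le\;
\frac{2|W|}{n}\sqrt{N(\Av r+\ln2)}\;\le\;c\,\varepsilon_L\;.
\ee

Now let $\PP$ be any translation invariant quenched state. Its conditional laws,
restricted to $\Lambda$, belong to ${\cal M}_L(J)$, and $\PP(f_L)=\PP(f)$.
Therefore
\be\label{ml}
|\PP(f)-m_L|\;\le\;c\,\varepsilon_L\;.
\ee
The number $m_L$ does not depend on $\PP$, and $\varepsilon_L\to0$. Since the
test functions determine the measure, $\PP=\PP_\b$.
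\hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{lim}}.\\
Assertion (2) follows from (\ref{key}) and (\ref{ml}).

For (1), let $C$ be the set of bonds of the torus that have no representative
inside $\Lambda$. Each of them has a representative in $\partial B(\Lambda)$, so
that (\ref{surf}) holds for $C$. The translation symmetry of the torus gives
$\Q_L^{(\Pi)}(f)=\Q_L^{(\Pi)}(f_L)$.

If $\b<\infty$, the interpolation along $C$ joins the free system, at $t=0$, to
the periodic one, at $t=1$. By Theorem \ref{rep},
$S(\Q^0|\Q^1)\le c\b^2N/L$. Then (\ref{ent}) gives
\[
|\Q_L^{(\Pi)}(f_L)-m_L|\;\le\;c\,\b L^{-1/2}\;,
\]
and we conclude by (\ref{ml}). If $\b=\infty$, the periodic ground states satisfy
(\ref{rinf}) with $D$ replaced by $\sum_{b\in C}a_b|J_b|$. The derivation of
(\ref{key}) applies to them unchanged, and we conclude again by (\ref{ml}).

For (3) take $L_k=k^8$, so that $\sum_k\varepsilon_{L_k}<\infty$. By (\ref{all}),
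for almost every $J$,
\[
\sum_k\ \sup_{\mu\in{\cal M}_{L_k}(J)}\mu\big(|f_{L_k}-\PP_\b(f)|\big)\;<\;\infty\;.
\]
For such a $J$ and every Gibbs state $\mu$ we have $f_{L_k}\to\PP_\b(f)$
$\mu$-almost surely. Since $f$ is bounded and $L_{k+1}/L_k\to1$, the whole
sequence converges. For $\b=\infty$ we may take for $\mu$ the point mass at any
ground state.
\hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{meta}}.\\
Let $X$ be the finite set of values of the vector $\s_{\cal G}=(\s_b)_{b\in\cal
G}$, and let $\rho$ be the random law of this vector under $\Gamma$. The linear
span of $1$ and of the $\s_b$, $b\in\cal G$, is an algebra which separates the
points of $X$. It therefore contains all functions on $X$. Consequently every
positive function $w$ on $X$ is proportional to
$\exp(\b\sum_{b\in\cal G}a_b\delta_b\s_b)$ for some $\delta$. Reweighting by $w$
turns $\rho(u)$ into $\rho(u)w(u)/\rho(w)$, where $\rho(w)=\sum_u\rho(u)w(u)$.

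Let $g$ be a compactly supported Lipschitz function of finitely many couplings,
including those of $\cal G$. Write $\mathbf E$ for the expectation in a
metastate. Its barycenter is $\PP_\b$ by Theorem \ref{uni}. The covariance
property and a shift of the Gaussian variables give, for $u\in X$,
\be\label{sti}
\mathbf E\left[g(J)\,\frac{\rho(u)w(u)}{\rho(w)}\right]\;=\;
\PP_\b\Big(g(J-\delta)\,e^{\delta\cdot J-|\delta|^2/2}\,
{\bf 1}_{\s_{\cal G}=u}\Big)\;.
\ee
For large $L$ the same identity holds for the periodic Gibbs distribution, with
$\Q_L^{(\Pi)}$ on the right. The function on the right is a multiple of a test
function. By (\ref{per}), every limit point of the periodic laws of $(J,\rho)$
satisfies (\ref{sti}) as well.

Divide (\ref{sti}) by $w(u)$ and sum over $u$. This determines
$\mathbf E[g(J)/\rho(w)]$ for all positive $w$. Its derivatives at $w\equiv1$
determine all the moments $\mathbf E[g(J)\rho(u_1)\cdots\rho(u_j)]$, and hence
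the law of $(J,\rho)$. The periodic laws are tight, so they converge.

If $\B$ consists of all nonempty finite sets, we take for $\cal G$ the nonempty
subsets of an arbitrary cube.
\hfill$\Box$
\\\\
{\bf Proof of Theorem \ref{temp}}.\\
Consider the free system on $\Lambda$. Its potential $U=\sum_ba_bY_b$ is a linear
function of $Y$. The second inequality in (\ref{t2}), expanded at $\lambda=0$,
bounds its variance:
\be\label{cv}
0\;\le\;P''(\b)\;=\;\Av{\rm Var}_{\o_J}(U)\;\le\;{\rm Var}_\nu(U)\;\le\;
\sum_{b\in B(\Lambda)}a_b^2\;\le\;KN\;.
\ee
Thus both $p$ and $K\b^2/2-p$ are convex, which proves the statement on the
pressure. By (\ref{def}) and (\ref{cv}),
\[
S(\Q_{\b'}|\Q_\b)\;=\;P(\b)-P(\b')-(\b-\b')P'(\b')\;\le\;KN(\b-\b')^2/2\;,
\]
while $S(\Q_\infty|\Q_\b)\le\ln2+N/\b$ by Lemma \ref{low}. We insert these bounds
in (\ref{ent}), divide by $n$, and let $L\to\infty$ using (\ref{all}). This gives
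(\ref{lip}).
\hfill$\Box$
\\\\
{\bf Outlook}\\
Theorem \ref{uni} does not say that the Gibbs state is unique at fixed couplings.
The conditional law of the spins under $\PP_\b$ may be a mixture of two pure
states, as in the droplet picture, or of infinitely many, as in the mean field
one. What we have shown is that the alternative concerns a single canonical
measure, and that it cannot depend on how the volume is sent to infinity.

Three questions are left open by our proofs. For the nearest neighbor model at
positive temperature we determine the barycenter of the metastate and its
one-bond marginals, but not the whole metastate. For free boundary conditions we
obtain convergence only after a spatial average. Finally, Lemma \ref{conv} uses
both the symmetry and the log-concavity of the couplings, so that $\pm1$
couplings, a ferromagnetic bias and a uniform external field are not covered.

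\end{document}
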